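\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\numberwithin{equation}{section}

\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}[cor]{Proposition}
\newtheorem{lem}[cor]{Lemma}
\newtheorem{them}[cor]{Theorem}

\theoremstyle{definition}
\newtheorem{defi}[cor]{Definition}
\newtheorem{notation}[cor]{Notation}
\newtheorem{remark}[cor]{Remark}

\newcommand{\A}{{\mathcal A}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Topological order, string tension and the Potts model]
{Topological order, string tension\\ and the Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much string tension a Levin-Wen string net can carry.
Given any unitary fusion category $\A$, weight each non-empty edge in the
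ground states on the honeycomb lattice by $e^{-\beta/2}$. We prove that the
associated local Hamiltonian has a spectral gap, uniformly in the size of
the torus, and remains in the Turaev-Viro phase of $\A$, for every
$\beta\geq0$ below the critical coupling $\beta_c$ of the triangular-lattice
Potts model with $Q=\dim\A$ states. Above $\beta_c$, no gapped local
Hamiltonian has this ground space. For Fibonacci anyons the gap is open
exactly when $e^{\beta}<2\cos(\pi/15)$. The link with the Potts model is an
extension of Tutte's golden identity to inclusions of fusion categories. It
also shows that the chromatic polynomial of every loopless planar graph is
positive at $3+\sqrt3$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A quantum wave function on a two-dimensional lattice determines a classical
model of statistical mechanics, whose Boltzmann weights are the squared
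amplitudes. Much of what is believed about topological phases of matter
comes from reading this correspondence backwards. One identifies the
classical model, locates its critical point, and predicts that the quantum
system has a gap and supports anyons on the disordered side. The
best-studied non-abelian example involves nets of Fibonacci strings. Their
amplitudes are values of the chromatic polynomial at $\phi+1$, where $\phi$
is the golden ratio, and Tutte's golden identity \cite{Tutte} turns the
squares into values at $\phi+2$. The classical model is therefore a Potts
model with $Q=\phi+2$ states \cite{FF,FFNWW}.

Fendley and Krushkal \cite{FK,FK2} supplied the algebra behind this picture.
They described the domain walls of the Potts model by the chromatic algebra
and explained the golden identity within it. Among their motivations was the
expectation that such net models are governed at long distances by a
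topological quantum field theory. This is a statement about the spectrum of
a Hamiltonian, and the classical model does not by itself provide it. The
spectrum is known at the Levin-Wen point \cite{LW}, where the terms of the
Hamiltonian commute, and the gap survives sufficiently small perturbations
\cite{BHM,MZ}. Away from that point, for non-integer $Q$, the evidence has
been heuristic or numerical \cite{FFNWW,MHFV,XZZ}.

The main purpose of this paper is to prove the prediction for string nets
with tension, up to the exact critical point, and for every unitary fusion
category $\A$. The ground states are those of Levin and Wen, multiplied by
$e^{-\beta/2}$ for each edge carrying a string. Let $Q=\dim\A$ be the sum of
the squares of the quantum dimensions, and define $\beta_c>0$ by
\begin{equation}\label{critical}
e^{3\beta_c}-3e^{\beta_c}=Q-2 .
\end{equation}
We show in theorem \ref{main} that for $0\leq\beta<\beta_c$ the natural local
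Hamiltonian has a gap independent of the system size. Its ground space is
the image of the Levin-Wen ground space under a finite-time evolution with
exponentially decaying interactions, so the system is in the topological
phase of $\A$. For $\beta>\beta_c$ the gap closes, and no other local
Hamiltonian with the same ground space can restore it. The same holds at
$\beta_c$ when $Q\leq4$, which includes the Fibonacci case. The threshold
thus depends on the category only through its dimension. The density of
strings jumps there precisely when $Q>4$.

A second result concerns the chromatic polynomial itself. For any inclusion
$\D\subset\A$ of unitary fusion categories, its value on a planar graph at
$\dim\A/\dim\D$ is a sum of squares. The golden identity is the case in
which the sum has a single term. The even part of the $E_6$ subfactor gives
positivity at $3+\sqrt3=4.732\ldots$, inside the interval $[4,5)$ of the
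Birkhoff-Lewis conjecture \cite{BL}.

Several earlier results are close to ours. For the toric code the
deformation was studied in \cite{AFF,CC}. There, and whenever $\A$ comes from
a finite group, the Hamiltonian is essentially the generator of a Markov
chain on colorings, and its gap is accessible through the classical mixing
theory of \cite{MOS,Alexander}. For a general category no such Markov chain
is available. A Potts model with $\dim\A$ states appears in the mean-field
analysis of Dusuel and Vidal \cite{DV}. Sahay, von Keyserlingk, Verresen and
Zhang \cite{SKVZ} argued that the strongly deformed toric code admits no
gapped parent Hamiltonian. For general tensor network states there is a gap
criterion \cite{KLP}, which requires an approximate factorization of
operators on the boundary of a region.

Those boundary operators do not commute here, and we do not factorize them.
Instead we show that a quantum boundary condition can never have more
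influence than the wired boundary condition of the random-cluster model.
From this we build the unitary evolution directly, and we deduce the gap
from it. This reverses the usual order, in which the gap is used to
construct the evolution \cite{HW,BMNS}. The probabilistic input is the
location and sharpness of the random-cluster transition \cite{BDC,DRT}.

Section \ref{sec:nets} reviews the Levin-Wen model and states the main
theorem. In section \ref{sec:chromatic} we show that its ground states obey
the contraction-deletion rules, and we give the application to the chromatic
polynomial. Section \ref{sec:boundary} estimates the influence of the
boundary below the critical tension, and section \ref{sec:gap} proves the
gap. Tensions at and above the threshold are treated in section
\ref{sec:beyond}. Some questions are collected in section
\ref{sec:questions}.

\section{String nets, the Levin-Wen model and string tension}
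\label{sec:nets}

Let $\A$ be a unitary fusion category with more than one simple object.
Write $d_x$ for the dimension of a simple object $x$, and
$\dim\A=\sum_xd_x^2$. The spaces $\Hom(1,X)$ have the inner product
$\alpha^*\alpha'$, for which cyclic rotation of tensor factors is unitary.

Consider the honeycomb lattice on a torus with $L\times L$ hexagons, $L$
large. We call the hexagons {\em sites}. They form a triangular lattice with
vertex set $({\mathbb Z}/L)^2$, and we use the same letter $e$ for an edge of
the honeycomb and for the dual {\em bond} joining two sites. A set of sites
is a {\em disk} if the union of its closed hexagons is a disk. A {\em box} is
a product of two cyclic intervals, either of which may be the whole circle.
Let $\Lambda_r(p)$ be the box of sites whose coordinates are within $r$ of
those of $p$. It is a disk for $r\leq L/4$.

Each vertex of the honeycomb carries the Hilbert space
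$\bigoplus_{x,y,z}\Hom(1,x\otimes y\otimes z)$, where the simple objects
$x,y,z$ label its three half-edges. The total Hilbert space is the tensor
product over the vertices. An edge is {\em matched} if its halves have dual
labels. An operator is supported on a set of sites if it acts only on the
vertices of those hexagons.

A graph drawn in a disk, with some half-edges ending on the boundary, has an
{\em evaluation map} $\ev$ with values in the direct sum of the spaces
$\Hom(1,\text{boundary labels})$. It vanishes unless all internal edges are
matched. On matched states it composes the vertex vectors in $\A$ and
multiplies by $\sqrt{d_x}$ for each internal edge labeled $x$. Evaluation can
be carried out in stages, starting with any smaller disk. For a disk of
sites $K$, let $\ev_K$ be the evaluation of the graph formed by the vertices
and edges of its hexagons.

The Levin-Wen plaquette operator is $B_p=(\dim\A)^{-1}\ev_p^*\ev_p$. For a
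set of sites $A$, put $P_A=\prod_{p\in A}B_p$, and let $V_A$ be its range. We
use the following standard facts; see \cite{LW,KKR,Kirillov}, and \cite{GHK}
for these conventions.

(1) The evaluation of a tree is unitary on its matched states.

(2) The $B_p$ are commuting orthogonal projections, and $B_p$ changes labels
only on the six edges of $p$. For a disk $K$,
$P_K=(\dim\A)^{-|K|}\ev_K^*\ev_K$.

(3) The dimension of the common range $V$ of all the $B_p$ on the torus is
the number of simple objects in the Drinfeld center of $\A$. In particular it
is independent of $L$ and is at least $2$.

The space $V$ is the Turaev-Viro space of the torus. To introduce tension,
let $Z_e$ be the projection onto the states in which $e$ is {\em empty}, that
is, has the trivial label. (The label is read at a fixed end of $e$, so $Z_e$
acts on one vertex.) The $Z_e$ commute with each other, and $Z_e$ commutes
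with $B_p$ unless $e$ is an edge of $p$.

\begin{defi}\label{hamiltonian}
For $\beta\geq0$ let $S=\prod_ee^{\beta Z_e/2}$. Let $\Pi_A$ be the
orthogonal projection onto $SV_A$, and $\Pi$ the orthogonal projection onto
$\G_\beta=SV$. The {\em string-net Hamiltonian with tension $\beta$} is
$$H_\beta=\sum_p\,(1-\Pi_{\{p\}}).$$
\end{defi}

The factors of $S$ on bonds not touching $A$ commute with $P_A$, so they may
be omitted from the definition of $\Pi_A$. Hence $\Pi_A$ is supported on $A$,
and each term of $H_\beta$ acts on one hexagon. The kernel of $H_\beta$ is
$\G_\beta$. At $\beta=0$ this is the Levin-Wen Hamiltonian; for $\beta>0$
neighboring terms do not commute. More generally, by a {\em local
Hamiltonian} we mean a sum of one self-adjoint term for each site, with norms
and diameters of supports bounded independently of $L$.

\begin{them}\label{main}\sl
Let $Q=\dim\A$, and let $\beta_c$ be given by (\ref{critical}).

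{\rm (a)} For every $\beta_0<\beta_c$ there are constants $\gamma,c,C>0$,
independent of $L$, such that for all $0\leq\beta\leq\beta_0$,
$$H_\beta\geq\gamma\,(1-\Pi).$$
Moreover $\G_\beta=U\G_0$, where $U$ is the evolution for time $\beta$ under
a time-dependent Hamiltonian $\sum_{p}\sum_{r\geq1}h_{p,r}(t)$, with
$h_{p,r}(t)$ supported on $\Lambda_r(p)$ and $\|h_{p,r}(t)\|\leq Ce^{-cr}$.

{\rm (b)} Suppose that $\beta>\beta_c$, or that $\beta=\beta_c$ and
$Q\leq4$. Then the spectral gap of any sequence of local Hamiltonians with
ground space $\G_\beta$ tends to zero as $L\to\infty$.
\end{them}

For the Fibonacci category $Q-2=\phi=2\cos(\pi/5)$, so
$e^{\beta_c}=2\cos(\pi/15)$. Part (a) is proved in section \ref{sec:gap} and
part (b) in section \ref{sec:beyond}.

\section{The ground states and the chromatic polynomial}
\label{sec:chromatic}

In this section we show that the empty edges of a Levin-Wen ground state are
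distributed like the monochromatic bonds of a random coloring with $Q$
colors, even though $Q$ need not be an integer. It costs nothing to work more
generally. Let $\D\subset\A$ be a proper fusion subcategory, let $Z_e$ be the
projection onto the labels in $\D$, and set
$$Q=\dim\A/\dim\D>1 .$$
Theorem \ref{main} concerns the case of trivial $\D$.

Let $K$ be a disk with boundary circle $\partial K$. An operator on the
matched states of $K$ is {\em interior} if it acts only on the edges and
vertices of the open disk, and preserves the labels of the edges that meet
$\partial K$. Examples are the $Z_e$ for edges $e$ of the open disk, and the
compression to matched states of any operator on vertices which are neither
on $\partial K$ nor adjacent to it.

\begin{lem}\label{ring}\sl
There is a linear functional $\tau_K$ such that, for every interior operator
$O$ and every edge $e$ of $\partial K$,
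$$P_K\,O\,P_K=\tau_K(O)\,P_K,\qquad
P_K\,OZ_e\,P_K=Q^{-1}\tau_K(O)\,P_K .$$
\end{lem}

{\em Proof.} The space of matched states decomposes as
$$\bigoplus_{y,x}\ {\mathcal H}_{\rm in}(y)\otimes{\mathcal H}_{\partial}(y,x).$$
Here $y$ lists the labels of the half-edges meeting $\partial K$ from inside,
$x$ is the label of $e$, and the two factors describe the open disk and the
circle. For $a\in{\mathcal H}_{\rm in}(y)$, let $\hat a$ be the evaluation of
the open disk, including the factors $\sqrt{d}$ for all of its edges. We
claim that for any vector $u$ in the target of $\ev_K$,
\begin{equation}\label{ring sum}
\sum_b\,\bigl|\langle u,\ev_K(a\otimes b)\rangle\bigr|^2
=d_x^2\,\|u\|^2\,\|\hat a\|^2,
\end{equation}
where $b$ runs over an orthonormal basis of ${\mathcal H}_\partial(y,x)$.

We may assume that $u$ has definite boundary labels. The inner product in
(\ref{ring sum}) is then the value of a closed diagram on the sphere. The
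path $\partial K\smallsetminus e$ is a tree, and the complement of its
neighborhood is a disk. That disk contains three disjoint pieces: the vector
$\hat a$, the adjoint of $u$, and an arc labeled $x$. Together they define a
vector of squared norm $d_x\|u\|^2\|\hat a\|^2$. Since the evaluation of the
tree is unitary, summing over $b$ gives this squared norm. The normalization
of the edge $e$ supplies one more factor $d_x$, which proves
(\ref{ring sum}).

Thus the reduced density matrix of $\ev_K^*u$ on ${\mathcal H}_{\rm in}(y)$,
for a given label $x$, is $d_x^2\|u\|^2$ times a matrix depending on neither
$u$ nor $x$. The vectors $\ev_K^*u$ make up the range of $P_K$. Summing over
all $x$ gives the first formula, and summing over $x$ in $\D$ gives the
second. \qed

The first formula is the known local indistinguishability of Levin-Wen
ground states, cf.\ \cite{QW}. We now use the second one.

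\begin{notation}
For a set of bonds $\omega$, write $Z_\omega=\prod_{e\in\omega}Z_e$ and
$w_f(\omega)=\|Z_\omega f\|^2$. The bonds of $\omega$ are {\em open} and the
others {\em closed}. The {\em clusters} of $\omega$ are the connected
components it defines on the set of all sites, and $k(\omega)$ is their
number.
\end{notation}

\begin{prop}\label{rules}\sl
Let $A$ be a disk, $f\in V_A$, and $e\notin\omega$. Then:

{\rm (1)} If the ends of $e$ are joined by an open path in $A$, then
$w_f(\omega\cup e)=w_f(\omega)$.

{\rm (2)} If the ends of $e$ lie in different clusters, at least one of which
is contained in $A$, then $w_f(\omega\cup e)=Q^{-1}w_f(\omega)$.

{\rm (3)} In all cases $w_f(\omega\cup e)\leq w_f(\omega)$.
\end{prop}

{\em Proof.} In (1), the path and $e$ form a simple closed curve. Suppose
that the edges crossed by the path have labels in $\D$, and that $e$ has a
label $x$ outside $\D$. The part of the diagram inside the curve evaluates in
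$\Hom(1,x\otimes X)$ with $X$ in $\D$, and this space is zero. Hence
$\ev_AZ_\omega(1-Z_e)=0$, and so $(1-Z_e)Z_\omega f=0$.

In (2), take a cluster contained in $A$ and containing one end of $e$. If
the other end lies in a hole of this cluster, let $K$ be that hole.
Otherwise let $K$ be the cluster with its holes filled. In either case
$K\subset A$ is a disk, and $\partial K$ contains $e$ and no edge of
$\omega$. Write $Z_\omega=Z_{\rm in}Z_{\rm out}$ according to the position of
the edges relative to $\partial K$. Then $Z_{\rm in}$ is interior and
$Z_{\rm out}f\in V_K$, so lemma \ref{ring} applies.

Statement (3) holds because $Z_e$ is a projection. \qed

These are the rules obeyed by the terms $Q^{k(\omega)}$ in the expansion of
the chromatic polynomial, and so by the trace of the chromatic algebra
\cite[section 3]{FK}. On the sphere they determine $w_f$ completely.

\begin{cor}\label{squares}\sl
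Let $G$ be a loopless planar graph. Then $\chi_G(\dim\A/\dim\D)\geq0$. In
particular $\chi_G(3+\sqrt3)>0$.
\end{cor}

{\em Proof.} We may assume that $G$ is a spanning subgraph of a simple
triangulation $T$ of the sphere with $n\geq4$ vertices. Put the string-net
Hilbert space on the trivalent graph dual to $T$, and let $f$ be the unit
vector proportional to $\ev^*(1)$, where $\ev$ evaluates the entire closed
diagram. Then $f\in V_K$ for every disk $K$, and the proof of proposition
\ref{rules} applies with the whole sphere in place of $A$. It gives
$w_f(\omega)=Q^{k(\omega)-n}$. Therefore
\begin{equation}\label{sos}
\chi_G(Q)=\sum_{\omega\subset E(G)}(-1)^{|\omega|}Q^{k(\omega)}
=Q^n\,\Bigl\|\prod_{e\in E(G)}(1-Z_e)\,f\Bigr\|^2 .
\end{equation}

The even part of the $E_6$ subfactor is a unitary fusion category with simple
objects $1,g,\rho$ of dimensions $1,1,1+\sqrt3$ \cite{Izumi}. Taking
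$\D=\{1,g\}$ gives $Q=3+\sqrt3$. By (\ref{sos}),
$\chi_G(Q)\geq\chi_T(Q)\geq0$. If $\chi_T(Q)$ were zero, the Galois conjugate
$3-\sqrt3$ would also be a root. But planar triangulations have no chromatic
roots in $(1,2)$ \cite{BL}. \qed

\begin{remark}
Take $\A$ to be the Fibonacci category, $\D$ trivial and $G=T$. Only one
labeling contributes to (\ref{sos}), and its amplitude is proportional to
$\chi_T(\phi+1)$. This is the golden identity; see \cite{FK2,AK} for its
other proofs and extensions.
\end{remark}

\section{The influence of the boundary}
\label{sec:boundary}

It will be useful to let the tension vary from edge to edge. For a vector
$b=(b_e)$ of non-negative numbers, put $v_e=e^{b_e}-1$ and
$$W_b=\prod_ee^{b_eZ_e}=\prod_e(1+v_eZ_e),\qquad
\langle f,g\rangle_b=\langle f,W_b\,g\rangle .$$
We write $\langle\ ,\ \rangle_\beta$ when all the $b_e$ equal $\beta$. Thus
$\|f\|_\beta=\|Sf\|$. Expanding the product shows that every $f\neq0$
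defines a probability measure on sets of bonds,
\begin{equation}\label{measure}
\nu_f(\omega)=\frac{w_f(\omega)}{\|f\|_b^2}\,\prod_{e\in\omega}v_e .
\end{equation}

We compare it with the random-cluster model, in which $w_f(\omega)$ is
replaced by $Q^{k(\omega)}$. Let $\varphi^0_A$ be the free random-cluster
measure on the bonds with both ends in $A$. Let $\varphi^1_A$ be the wired
measure on the bonds with at least one end in $A$, in which all sites outside
$A$ count as connected. Since $Q>1$, these measures satisfy the FKG
inequality and increase stochastically with the $v_e$, and $\varphi^0_A$
increases with $A$ \cite{Grimmett}.

Beffara and Duminil-Copin \cite{BDC} proved that on the triangular lattice
the critical point satisfies $v^3+3v^2=Q$, which is (\ref{critical}), and
that the critical point of the honeycomb lattice is dual to it.
Duminil-Copin, Raoufi and Tassion \cite{DRT} proved that on either lattice,
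below the critical point, the center of a wired box is connected to its
boundary with exponentially small probability.

In this section and the next we fix $\beta_0<\beta_c$ and consider only
tensions $0\leq b_e\leq\beta_0$. The positive constants $c,C$ may change from
line to line, and depend only on $\A$, $\D$ and $\beta_0$. By monotonicity,
\begin{equation}\label{decay}
\varphi^1_{\Lambda_r(p)}\bigl(p\leftrightarrow\Lambda_r(p)^c\bigr)\leq Ce^{-cr}.
\end{equation}

\begin{prop}\label{edge}\sl
Let $e=pq$ be a bond. There is a number $m_e(b)$ such that for all $r\leq L$
and all non-zero $f\in V_{\Lambda_r(p)}$,
$$\Bigl|\frac{\langle f,Z_ef\rangle_b}{\|f\|_b^2}-m_e(b)\Bigr|\leq Ce^{-cr}.$$
\end{prop}

{\em Proof.} The spaces $V_{\Lambda_r(p)}$ decrease with $r$, so we may
assume that $4\leq r\leq L/4$. Let $A=\Lambda_r(p)$ and
$A'=\Lambda_{\lfloor r/2\rfloor}(p)$.

Condition $\nu_f$ on the bonds not touching $A$. By proposition
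\ref{rules}(3), any other bond $e'$ is open with conditional probability at
most $v_{e'}/(1+v_{e'})$, given the states of all remaining bonds. By
\ref{rules}(2) this probability is $v_{e'}/(Q+v_{e'})$ if the ends of $e'$
are not connected in the wired sense. These two numbers are the conditional
probabilities of $\varphi^1_A$. The support of $\nu_f$ is closed under
deleting bonds, so Holley's criterion \cite[Theorem 4.8]{GHM} applies. It
shows that, on the bonds touching $A$,
\begin{equation}\label{domination}
\nu_f\ \text{ is stochastically dominated by }\ \varphi^1_A .
\end{equation}

Let $X$ be the set of sites of $A$ that are not connected to $A^c$. By
(\ref{decay}) and (\ref{domination}), $A'\subset X$ with probability at
least $1-Ce^{-cr}$. The value of $X$ is determined by the bonds not contained
in $X$. Given those bonds, \ref{rules}(1) and (2) show that the bonds inside
$X$ have law exactly $\varphi^0_X$.

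Now $\langle f,Z_ef\rangle_b/\|f\|_b^2$ is the $\nu_f$-expectation of the
ratio $w_f(\omega\cup e)/w_f(\omega)\in[0,1]$. When $p,q\in X$, this ratio is
$1$ if $p\leftrightarrow q$ and $Q^{-1}$ otherwise. Up to an error
$Ce^{-cr}$, the expectation is therefore an average of the numbers
$$Q^{-1}+(1-Q^{-1})\,\varphi^0_X(p\leftrightarrow q),\qquad A'\subset X\subset A.$$
They are nearly equal, because
$$\varphi^0_{A'}(p\leftrightarrow q)\leq\varphi^0_X(p\leftrightarrow q)
\leq\varphi^0_A(p\leftrightarrow q)
\leq\varphi^0_{A'}(p\leftrightarrow q)+Ce^{-cr}.$$
For the last inequality, condition $\varphi^0_A$ on the set of sites of $A'$
not connected to $A\smallsetminus A'$. This set contains $p$ with probability
at least $1-Ce^{-cr}$, and it carries a free measure.

Thus any two vectors in $V_A$ give the same expectation up to $Ce^{-cr}$. We
take for $m_e(b)$ the value on a fixed non-zero vector of $V$. \qed

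Consequently, changing the tension deep inside a region does little more
than rescale the inner product on its ground states.

\begin{lem}\label{change}\sl
Suppose that $b$ and $b'$ agree outside a set of bonds $\Gamma$, and that $D$
contains $\Lambda_r(p)$ for each end $p$ of each bond of $\Gamma$. Then there
is $\lambda>0$ such that
$$\Bigl|\log\frac{\lambda\|f\|_{b'}^2}{\|f\|_b^2}\Bigr|\leq C|\Gamma|\,e^{-cr}
\qquad\text{for all non-zero } f\in V_D .$$
\end{lem}

{\em Proof.} The derivative of $\log\|f\|_b^2$ with respect to $b_e$ is the
ratio estimated in proposition \ref{edge}. Integrate along the segment from
$b$ to $b'$. \qed

We return to constant tension $\beta\leq\beta_0$, and extend proposition
\ref{edge} to arbitrary operators. The result is the property called local
topological quantum order in \cite{MZ}.

\begin{prop}\label{order}\sl
Let $O$ be supported on $\Lambda_r(p)$, with $r\leq L/12$, and let
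$R=\Lambda_{3r}(p)$. Then for some scalar $m$,
$$\|\Pi_RO\,\Pi_R-m\,\Pi_R\|\leq Ce^{-cr}\|O\| .$$
\end{prop}

{\em Proof.} We may assume that $r$ is large. Let $K=\Lambda_{2r}(p)$, and
let $b$ equal $0$ on the edges of $\partial K$ and $\beta$ elsewhere. Let $D$
be the union of the boxes of radius $\lfloor r/2\rfloor$ about the sites
adjacent to $\partial K$. It lies in $R$, and none of its hexagons meets the
support of $O$. By lemma \ref{change} and polarization,
\begin{equation}\label{forms}
|\langle f,g\rangle_\beta-\lambda\langle f,g\rangle_b|
\leq Ce^{-cr}\|f\|_\beta\|g\|_\beta\qquad\text{for } f,g\in V_D .
\end{equation}

The operator $O'=S^{-1}OS$ has the same support as $O$, so it preserves
$V_D$. It also satisfies $\|O'f\|_\beta\leq\|O\|\,\|f\|_\beta$. Write
$W_b=W_{\rm in}W_{\rm out}$ according to the position of the edges relative
to $\partial K$. For $f\in V_R$ the vector $g=W_{\rm out}^{1/2}f$ lies in
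$V_K$, and lemma \ref{ring} gives
$$\langle f,O'f\rangle_b=\tau_K(W_{\rm in}O')\,\|g\|^2,\qquad
\langle f,f\rangle_b=\tau_K(W_{\rm in})\,\|g\|^2 .$$
The ratio $m$ of these two numbers does not depend on $f$. Apply
(\ref{forms}) to the pairs $(f,O'f)$ and $(f,f)$. This yields
$$|\langle Sf,O\,Sf\rangle-m\|Sf\|^2|\leq Ce^{-cr}\|O\|\,\|Sf\|^2$$
for all $f\in V_R$. The norm of an operator is at most twice its numerical
radius, and the proposition follows. \qed

\section{The spectral gap}
\label{sec:gap}

The proof of theorem \ref{main}(a) has three steps. We first obtain a weak
lower bound for the gap in a box, which decays with the size of the box but
more slowly than any exponential. We then construct the unitary $U$. Finally
we use the weak bound to compare $H_\beta$ with the Levin-Wen Hamiltonian
conjugated by $U$.

For a box $R$, let $H_R=\sum_{p\in R}(1-\Pi_{\{p\}})$. Note that
$\|(1-\Pi_R)Sf\|$ is the distance from $f$ to $V_R$ in the norm
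$\|\cdot\|_\beta$.

\begin{lem}\label{weak gap}\sl
If both sides of the box $R$ have length at most $n$, then
$$1-\Pi_R\leq e^{C\log^2(n+1)}\,H_R .$$
\end{lem}

{\em Proof.} First suppose that $n$ is bounded. The operators in the
statement do not change if the tension is removed from the bonds not
touching $R$. The weighted and unweighted norms then differ by a bounded
factor, and the claim follows from $1-P_R\leq\sum_{p\in R}(1-B_p)$.

Now let $R=I\times J$ with $n=|I|\geq|J|$ large. Divide $I$ into two
intervals of nearly equal length, so that $R=R_1\sqcup R_2$. Put
$\ell=\lceil C_1\log n\rceil$, with $C_1$ a large constant. Let $A_i$ be the
box of sites of $R$ whose first coordinate is within $\ell+1$ of $R_i$. Its
first side has length at most $2n/3$. We will show that
\begin{equation}\label{recursion}
1-\Pi_R\leq n^{C}\bigl[(1-\Pi_{A_1})+(1-\Pi_{A_2})\bigr].
\end{equation}
After $O(\log n)$ rounds of subdivision all the boxes are bounded, so
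(\ref{recursion}) implies the lemma.

Let $\Gamma$ be the set of bonds joining $R_1$ to $R_2$, and let $b$ equal
$0$ on $\Gamma$ and $\beta$ elsewhere. Put $D=A_1\cap A_2$. All but $O(\ell)$
bonds of $\Gamma$ satisfy the hypothesis of lemma \ref{change} with $r=\ell$.
Removing the tension from each exceptional bond changes squared norms by a
factor at most $e^{\beta_0}$. Since $|\Gamma|e^{-c\ell}\leq1$ for large
$C_1$, there is $\lambda>0$ with
\begin{equation}\label{equivalent}
n^{-C}\|g\|_\beta\leq\lambda\|g\|_b\leq n^{C}\|g\|_\beta
\qquad\text{for } g\in V_D .
\end{equation}

The orthogonal projection onto $W_b^{1/2}V_{R_i}$ belongs to the $*$-algebra
generated by the $B_p$ with $p\in R_i$ and the $Z_e$ with $e\notin\Gamma$
touching $R_i$. The algebras for $i=1,2$ commute. Hence the
$\langle\ ,\ \rangle_b$-orthogonal projections onto $V_{R_1}$ and $V_{R_2}$
commute, and their product is the projection onto $V_R$.

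Given $f$, let $f_i\in V_{A_i}$ be the nearest point to $f$ for
$\|\cdot\|_\beta$, at distance $\delta_i$. Let $g$ be the
$\langle\ ,\ \rangle_b$-orthogonal projection of $f_1$ onto $V_{R_2}$. Since
$f_1\in V_{R_1}$, we have $g\in V_R$. Since $f_2\in V_{R_2}$, we have
$\|f_1-g\|_b\leq\|f_1-f_2\|_b$. All three vectors lie in $V_D$, so
(\ref{equivalent}) gives
$$\|f-g\|_\beta\leq\delta_1+n^{C}\|f_1-f_2\|_\beta
\leq\delta_1+n^{C}(\delta_1+\delta_2).$$
This proves (\ref{recursion}). \qed

\begin{notation}
Write $\Pi_{p,r}=\Pi_{\Lambda_r(p)}$ for $1\leq r\leq L$, and $\Pi_{p,0}=1$.
These projections decrease with $r$, and $\Pi_{p,L}=\Pi$.
\end{notation}

\begin{lem}\label{flow}\sl
There is a unitary $U$ with the properties stated in theorem \ref{main}(a).
\end{lem}

{\em Proof.} Let the tension $t$ run from $0$ to $\beta$. The projections
depend smoothly on $t$. Since $\G_t$ is the image of $V$ under
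$e^{t\sum Z_e/2}$,
\begin{equation}\label{derivative}
\frac{d\Pi}{dt}=\frac12\sum_e\bigl[(1-\Pi)Z_e\Pi+\Pi Z_e(1-\Pi)\bigr].
\end{equation}
For each bond $e$ choose an end $p$, and put
$$O_{e,r}=\Pi_{p,r}\,Z_e\,\Pi_{p,r},\qquad
Y_e=\frac12\sum_{r=0}^{L-1}\,[O_{e,r},\Pi_{p,r+1}] .$$
Each commutator is anti-Hermitian and supported on $\Lambda_{r+1}(p)$. By
proposition \ref{edge}, $O_{e,r}$ is within $Ce^{-cr}$ of a multiple of
$\Pi_{p,r}$, which commutes with $\Pi_{p,r+1}$. So the commutator has norm at
most $Ce^{-cr}$. Moreover
$$[O_{e,r},\Pi_{p,r+1}]\,\Pi=(O_{e,r}-O_{e,r+1})\,\Pi .$$
The sum telescopes, and $Y_e\Pi=\frac12(1-\Pi)Z_e\Pi$. With $Y=\sum_eY_e$,
equation (\ref{derivative}) becomes $d\Pi/dt=[Y,\Pi]$. The solution of
$dU/dt=YU$, $U(0)=1$, therefore carries $\G_0$ onto $\G_t$. \qed

{\em Proof of theorem \ref{main}(a).} It remains to prove the gap. Consider
the commuting projections
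$$N_p=U(1-B_p)\,U^* .$$
Their common kernel is $\G_\beta$, so
\begin{equation}\label{commuting}
1-\Pi\leq\sum_pN_p .
\end{equation}
We use the Lieb-Robinson bound for time-dependent, exponentially decaying
interactions \cite{NSY}. It implies that for each $r$ there is an operator
$O$, supported on $\Lambda_r(p)$, with $\|N_p-O\|\leq Ce^{-cr}$. By
proposition \ref{order}, for $r\leq L/12$ the compression
$\Pi_{p,3r}N_p\Pi_{p,3r}$ is within $Ce^{-cr}$ of a multiple of $\Pi_{p,3r}$.
The multiple is itself at most $Ce^{-cr}$, because $N_p$ vanishes on the
non-zero subspace $\G_\beta$. After adjusting the constants,
$$\|N_p\,\Pi_{p,r}\|\leq Ce^{-cr}\qquad\text{for } 0\leq r\leq L .$$

Since $N_p\Pi=0$ and $\Pi_{p,r}-\Pi_{p,r+1}=\Pi_{p,r}(1-\Pi_{p,r+1})$, every
vector $\psi$ satisfies
$$\|N_p\psi\|\leq C\sum_{r=0}^{L-1}e^{-cr}\,\|(1-\Pi_{p,r+1})\psi\| .$$
The Cauchy-Schwarz inequality and lemma \ref{weak gap} now give
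$$N_p\leq C\sum_{r=1}^{L}e^{-cr}\,e^{C\log^2(2r+2)}\,H_{\Lambda_r(p)} .$$
Sum over $p$. Each term of $H_\beta$ occurs in at most $(2r+1)^2$ boxes of
radius $r$, and the resulting series in $r$ converges. Hence
$\sum_pN_p\leq CH_\beta$. Together with (\ref{commuting}), this completes the
proof of theorem \ref{main}(a). \qed

\section{Beyond the critical tension}
\label{sec:beyond}

In this section $\D$ is trivial and the tension is a constant $\beta>0$. Set
$v=e^\beta-1$. We first compare the ground states with the random-cluster
model on the whole torus, whose normalized partition function is
$${\mathcal Z}=\sum_\omega v^{|\omega|}\,Q^{k(\omega)-L^2}.$$

\begin{lem}\label{torus}\sl
For every unit vector $f\in V$ and every $\omega$,
$$w_f(\omega)\leq Q^{k(\omega)-L^2},\qquad
e^{-CL}{\mathcal Z}\leq\|f\|_\beta^2\leq{\mathcal Z},$$
where $C$ depends only on $\beta$.
\end{lem}

{\em Proof.} Let $\omega'$ be a spanning forest of $\omega$. Remove its leaves one
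at a time. When the leaf is $p$, proposition \ref{rules}(2) applies to the
disk $\{p\}$. Thus $w_f(\omega)\leq w_f(\omega')=Q^{k(\omega)-L^2}$, which
gives both upper bounds. By \ref{rules}(1) and (2), equality holds when
$\omega$ lies in a fixed box of side $L-2$. There are $O(L)$ bonds outside
this box, and closing them all decreases ${\mathcal Z}$ by a factor at most
$(1+v)^{O(L)}$. \qed

{\em Proof of theorem \ref{main}(b).} Suppose that, along a sequence
$L\to\infty$, local Hamiltonians $H$ with ground space $\G_\beta$ have gap at
least $\gamma>0$. The clustering theorem, cf.\ \cite{HK}, then applies in the
following form. If $F,F'$ have norm at most $1$ and are supported on sets
$A,A'$ at distance $r\geq2$, then for every $j$,
\begin{equation}\label{clustering}
\|\Pi FF'\Pi-\Pi F\,\Pi F'\Pi\|\leq C_j\,|A|\,|A'|\,r^{-j}.
\end{equation}
To see this, take a smooth function equal to $0$ on $(-\infty,0]$ and to $1$
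on $[\gamma,\infty)$. Integrating $\Pi[F,e^{itH}F'e^{-itH}]\Pi$ against its
Fourier transform gives $\Pi F(1-\Pi)F'\Pi$. The Fourier transform decays
rapidly and has a singularity of order $1/t$ at the origin. The Lieb-Robinson
bound shows that the commutator is at most
$C|A||A'|(e^{C|t|}-1)e^{-cr}$, and (\ref{clustering}) follows.

\smallskip

{\em The case $\beta>\beta_c$.} We begin by finding a ground state that
always contains a long string. Since $\dim V\geq2$, some non-zero $f\in V$ is
orthogonal to the empty configuration. Equivalently, $w_f$ vanishes on the
set of all bonds.

Suppose that the closed edges of $\omega$ form components of diameter at most
$L/10$ in the honeycomb, and open them one at a time. An edge lying on a
cycle of closed edges is covered by proposition \ref{rules}(2). Any other
edge is covered by \ref{rules}(1), by planar duality in a box around its
component. Each step multiplies $w_f$ by $Q^{-1}$ or by $1$, so
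$w_f(\omega)=0$. Therefore, in every configuration occurring in $Sf$, the
non-empty edges have a component of diameter greater than $L/10$.

Fix a small $\varepsilon>0$. Let $F_p$ be the projection onto the
configurations in which a path of non-empty edges joins
$\Lambda_{\varepsilon L}(p)$ to the complement of
$\Lambda_{2\varepsilon L}(p)$. The torus is covered by $O(\varepsilon^{-2})$
boxes of radius $\varepsilon L$, so some $F_p$ has expectation at least
$c\varepsilon^2$ in the state $Sf$. By translation invariance, the positive
operators $M_p=\Pi F_p\Pi$ all satisfy $\tr M_p\geq c\varepsilon^2$.

Choose at least $c\varepsilon^{-2}$ sites $p_i$, their number independent of
$L$, such that the boxes $\Lambda_{3\varepsilon L}(p_i)$ are disjoint. The
$F_{p_i}$ commute, so by (\ref{clustering}) the $M_{p_i}$ commute
asymptotically. They act on a space of fixed dimension $\dim V$. Along a
subsequence they converge to commuting, non-zero, positive semidefinite
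matrices. Diagonalize these simultaneously. At least a fraction $1/\dim V$ of
them have a positive entry in one common position, and so have a non-zero
product. Using (\ref{clustering}) again, we obtain a set $I$ of at least
$c\varepsilon^{-2}$ indices such that
\begin{equation}\label{many strings}
\bigl\|\Pi F_I\Pi\bigr\|\not\to0,\qquad\text{where } F_I=\prod_{i\in I}F_{p_i} .
\end{equation}

On the other hand, $Z_\omega F_I\leq Z_\omega$, and $Z_\omega F_I=0$ unless
the closed edges of $\omega$ cross each of the annuli indexed by $I$. By
lemma \ref{torus}, $\|\Pi F_I\Pi\|$ is at most $e^{CL}$ times the
random-cluster probability of these crossings on the torus. In each box
$\Lambda_{3\varepsilon L}(p_i)$, whatever happens outside it, the closed
edges are dominated by the wired dual measure on the honeycomb. That measure
is subcritical, because $\beta>\beta_c$. Hence
$$\|\Pi F_I\Pi\|\leq e^{CL}\bigl(CL^2e^{-c\varepsilon L}\bigr)^{|I|},$$
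with $c,C$ independent of $\varepsilon$. For small $\varepsilon$ this tends
to zero, contradicting (\ref{many strings}).

\smallskip

{\em The case $\beta=\beta_c$, $Q\leq4$.} Here we use the results of
Duminil-Copin, Li and Manolescu \cite{DLM} for the triangular lattice. There
is a unique infinite-volume measure $\varphi$, and it has no infinite
cluster. A rectangle of fixed shape is crossed by an open path, and also by a
path of closed edges, with probability bounded below, uniformly in the
configuration at a distance comparable to its size.

The domination (\ref{domination}) and the description of the measure on $X$
hold at every tension. They show that $\nu_f$ converges locally to $\varphi$
as $L\to\infty$, uniformly over non-zero $f\in V$. Let $\omega_e$ be the
indicator that $e$ is open. By (\ref{measure}), the expectations of $Z_e$ and
$Z_eZ_{e'}$ in the state $Sf$ are those of $\omega_e$ and
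$\omega_e\omega_{e'}$ under $\nu_f$, multiplied by $1+1/v$ and $(1+1/v)^2$.
In particular $\Pi Z_e\Pi$ is asymptotically scalar. So (\ref{clustering})
implies that $\Cov_\varphi(\omega_e,\omega_{e'})$ decays faster than any
power of the distance $r$ between $e$ and $e'$.

Let $J$ be the event that the ends of $e$ are connected without using $e$.
Conditioning on all the other bonds gives
$$\Cov_\varphi(\omega_e,\omega_{e'})
=\Bigl(\frac{v}{1+v}-\frac{v}{Q+v}\Bigr)\Cov_\varphi(1_J,\omega_{e'}).$$
The other bonds are stochastically larger when $e'$ is open than when it is
closed. Hence the right side is at least a positive constant times the
probability that $e'$ is pivotal for $J$.

This event occurs if two open paths join the ends of $e$ to the ends of $e'$,
and two paths of closed edges form, with $e$ and $e'$, a circuit separating
them. Draw four disjoint corridors from $e$ to $e'$, whose widths and
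separations are proportional to the distance from these bonds. Each path is
obtained by crossing $O(\log r)$ rectangles in its own corridor, and
prescribing boundedly many bonds near $e$ and $e'$. The crossing estimates
and the FKG inequality give probability at least $r^{-C}$. This contradiction
completes the proof of theorem \ref{main}. \qed

The order of the transition is also inherited from the Potts model.

\begin{cor}\label{density}\sl
For $\beta\neq\beta_c$, the density of empty edges in any ground state of
$H_\beta$ converges as $L\to\infty$ to a limit $\varrho(\beta)$, which depends
on $\A$ only through $Q=\dim\A$. The function $\varrho$ has a jump at
$\beta_c$ if and only if $Q>4$.
\end{cor}

{\em Proof.} For a unit vector $f\in V$, the function
$L^{-2}\log\|f\|_\beta^2$ is convex in $\beta$, and its derivative is three
times the density of empty edges in $Sf$. By lemma \ref{torus} it converges,
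uniformly in $f$, to the random-cluster free energy minus $\log Q$. The free
energy is differentiable exactly where the infinite-volume measure is unique
\cite{Grimmett}. This is so for $\beta\neq\beta_c$ \cite{BDC}, and at
$\beta_c$ if and only if $Q\leq4$ \cite{DLM}. \qed

\section{Concluding remarks and questions}
\label{sec:questions}

\subsection{}
Sections \ref{sec:chromatic}--\ref{sec:gap} were written for an arbitrary
proper subcategory $\D$. So theorem \ref{main}(a) also holds when only the
strings outside $\D$ are given tension, with $Q=\dim\A/\dim\D$ in
(\ref{critical}). The gap argument in section \ref{sec:gap} uses the Potts
model only through proposition \ref{edge}. It should be useful for other
families of two-dimensional tensor network states obtained by deforming a
commuting Hamiltonian.

\subsection{}
Theorem \ref{main} leaves out the single value $\beta=\beta_c$ when $Q>4$.
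Because the transition is then of first order, we expect the gap at that
point to be exponentially small in $L$. For $Q\leq4$ it would be interesting
to find the rate at which the gap closes as $\beta$ increases to $\beta_c$.

\subsection{}
Our wave functions have the Levin-Wen normalization of the trivalent vertex,
as in \cite{FFNWW}. The models of \cite{FF,Fendley} weight vertices
differently. In the Potts language this adds interactions among three or more
spins, and the expansion (\ref{measure}) need not remain positive. We do not
know how to prove the analogue of proposition \ref{edge} for them. Our method
also does not locate the transition of the Hamiltonian $H_0-h\sum_eZ_e$,
whose ground states are not known explicitly.

\subsection{}
Corollary \ref{squares} verifies the Birkhoff-Lewis conjecture at an isolated
point and does not give an interval. Real chromatic roots of planar graphs
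approach $4$ from below \cite{Royle} and are dense in almost all of $(3,4)$
\cite{PT}, while the positivity at $\phi+2$ is explained by (\ref{sos}). Is
there a formula of a similar kind for a continuous range of $Q\geq4$, where
the trace pairing on the chromatic algebra is positive definite
\cite[section 7]{FK}?

\begin{thebibliography}{99}

\bibitem{AK} I. Agol and V. Krushkal, {\em Structure of the flow and Yamada
polynomials of cubic graphs}, arXiv:1801.00502.

\bibitem{Alexander} K.S. Alexander, {\em On weak mixing in lattice models},
Probab. Theory Related Fields 110 (1998), 441--471.

\bibitem{AFF} E. Ardonne, P. Fendley and E. Fradkin, {\em Topological order
and conformal quantum critical points}, Ann. Physics 310 (2004), 493--551.

\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims, {\em
Automorphic equivalence within gapped phases of quantum lattice systems},
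Comm. Math. Phys. 309 (2012), 835--871.

\bibitem{BDC} V. Beffara and H. Duminil-Copin, {\em The self-dual point of
the two-dimensional random-cluster model is critical for $q\geq1$}, Probab.
Theory Related Fields 153 (2012), 511--542.

\bibitem{BL} G.D. Birkhoff and D.C. Lewis, {\em Chromatic polynomials},
Trans. Amer. Math. Soc. 60 (1946), 355--451.

\bibitem{BHM} S. Bravyi, M.B. Hastings and S. Michalakis, {\em Topological
quantum order: stability under local perturbations}, J. Math. Phys. 51
(2010), 093512.

\bibitem{CC} C. Castelnovo and C. Chamon, {\em Quantum topological phase
transition at the microscopic level}, Phys. Rev. B 77 (2008), 054433.

\bibitem{DLM} H. Duminil-Copin, J.-H. Li and I. Manolescu, {\em Universality
for the random-cluster model on isoradial graphs}, Electron. J. Probab. 23
(2018), no. 96.

\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion, {\em Sharp phase
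transition for random-cluster and Potts models via decision trees}, Ann. of
Math. 189 (2019), 75--99.

\bibitem{DV} S. Dusuel and J. Vidal, {\em Mean-field ansatz for topological
phases with string tension}, Phys. Rev. B 92 (2015), 125150.

\bibitem{Fendley} P. Fendley, {\em Topological order from quantum loops and
nets}, Ann. Physics 323 (2008), 3113--3136.

\bibitem{FF} P. Fendley and E. Fradkin, {\em Realizing non-Abelian statistics
in time-reversal-invariant systems}, Phys. Rev. B 72 (2005), 024412.

\bibitem{FK} P. Fendley and V. Krushkal, {\em Link invariants, the chromatic
polynomial and the Potts model}, arXiv:0806.3484.

\bibitem{FK2} P. Fendley and V. Krushkal, {\em Tutte chromatic identities
from the Temperley-Lieb algebra}, Geom. Topol. 13 (2009), 709--741.

\bibitem{FFNWW} L. Fidkowski, M. Freedman, C. Nayak, K. Walker and Z. Wang,
{\em From string nets to nonabelions}, Comm. Math. Phys. 287 (2009),
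805--827.

\bibitem{GHM} H.-O. Georgii, O. H\"aggstr\"om and C. Maes, {\em The random
geometry of equilibrium phases}, in Phase Transitions and Critical Phenomena,
vol. 18, Academic Press, 2001, 1--142.

\bibitem{GHK} D. Green, P. Huston, K. Kawagoe, D. Penneys, A. Poudel and
S. Sanford, {\em Enriched string-nets and their excitations}, Quantum 8
(2024), 1301.

\bibitem{Grimmett} G. Grimmett, {\em The random-cluster model}, Springer,
2006.

\bibitem{HK} M.B. Hastings and T. Koma, {\em Spectral gap and exponential
decay of correlations}, Comm. Math. Phys. 265 (2006), 781--804.

\bibitem{HW} M.B. Hastings and X.-G. Wen, {\em Quasiadiabatic continuation of
quantum states: the stability of topological ground-state degeneracy and
emergent gauge invariance}, Phys. Rev. B 72 (2005), 045141.

\bibitem{Izumi} M. Izumi, {\em The structure of sectors associated with
Longo-Rehren inclusions II. Examples}, Rev. Math. Phys. 13 (2001), 603--674.

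\bibitem{KLP} M.J. Kastoryano, A. Lucia and D. P\'erez-Garc\'{\i}a, {\em
Locality at the boundary implies gap in the bulk for 2D PEPS}, Comm. Math.
Phys. 366 (2019), 895--926.

\bibitem{Kirillov} A. Kirillov, Jr., {\em String-net model of Turaev-Viro
invariants}, arXiv:1106.6033.

\bibitem{KKR} R. Koenig, G. Kuperberg and B.W. Reichardt, {\em Quantum
computation with Turaev-Viro codes}, Ann. Physics 325 (2010), 2707--2749.

\bibitem{LW} M.A. Levin and X.-G. Wen, {\em String-net condensation: a
physical mechanism for topological phases}, Phys. Rev. B 71 (2005), 045110.

\bibitem{MHFV} M. Mari\"en, J. Haegeman, P. Fendley and F. Verstraete, {\em
Condensation-driven phase transitions in perturbed string nets}, Phys. Rev. B
96 (2017), 155127.

\bibitem{MOS} F. Martinelli, E. Olivieri and R.H. Schonmann, {\em For 2-D
lattice spin systems weak mixing implies strong mixing}, Comm. Math. Phys.
165 (1994), 33--47.

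\bibitem{MZ} S. Michalakis and J.P. Zwolak, {\em Stability of
frustration-free Hamiltonians}, Comm. Math. Phys. 322 (2013), 277--302.

\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young, {\em Quasi-locality
bounds for quantum lattice systems. I}, J. Math. Phys. 60 (2019), 061101.

\bibitem{PT} T.J. Perrett and C. Thomassen, {\em Density of chromatic roots
in minor-closed graph families}, Combin. Probab. Comput. 27 (2018), 988--998.

\bibitem{QW} Y. Qiu and Z. Wang, {\em Ground subspaces of topological phases
of matter as error correcting codes}, Ann. Physics 422 (2020), 168318.

\bibitem{Royle} G. Royle, {\em Planar triangulations with real chromatic
roots arbitrarily close to four}, arXiv:math/0511304.

\bibitem{SKVZ} R. Sahay, C. von Keyserlingk, R. Verresen and C. Zhang, {\em
Enforced gaplessness from states with exponentially decaying correlations},
preprint, 2025.

\bibitem{Tutte} W.T. Tutte, {\em More about chromatic polynomials and the
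golden ratio}, in Combinatorial Structures and their Applications (Calgary,
1969), 439--453.

\bibitem{XZZ} W.-T. Xu, Q. Zhang and G.-M. Zhang, {\em Tensor network
approach to phase transitions of a non-Abelian topological phase}, Phys. Rev.
Lett. 124 (2020), 130603.

\end{thebibliography}
\end{document}
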